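\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\E}{\mathcal E}
\newcommand{\bs}{\backslash}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Ergodic covers of moduli space]{The Teichm\"uller flow over a cover of moduli space is ergodic exactly when the cover is recurrent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Masur and Veech proved that the Teichm\"uller flow is ergodic over the moduli space of Riemann surfaces. We show that over an arbitrary cover of moduli space, the flow is ergodic if and only if Brownian motion on the cover is recurrent. For a regular cover, this happens exactly when the deck group is finite, or virtually $\Z$, or virtually $\Z^2$ with a power of every Dehn twist acting trivially.
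\end{abstract}

\maketitle

\section{Introduction}

Fix an oriented surface $\Sigma$ of genus $g$ with $p$ punctures, and assume that $m=3g-3+p$ is at least $2$. Its mapping class group $G$ acts properly discontinuously on the Teichm\"uller space $\T$, and the quotient is moduli space. The covers of moduli space are the orbifolds $H\bs\T$, where $H$ runs over the subgroups of $G$. The geodesic flow of the Teichm\"uller metric acts on the space $\Q^1$ of quadratic differentials of area one, and preserves the Masur--Veech measure. Both the flow and the measure descend to $H\bs\Q^1$.

Masur \cite{Mas1} and Veech \cite{Vee} proved ergodicity of the flow over moduli space. When $H$ has infinite index the measure is infinite, and the flow may or may not be ergodic. The closest earlier results are those of Coulon \cite{Cou} and Yang \cite{Yan}. They extended the Hopf--Tsuji--Sullivan dichotomy to groups with a contracting element, which include the non-elementary subgroups of $G$. The dichotomy relates recurrence of geodesics to divergence of the Poincar\'e series, but it does not say for which subgroups the series diverges.

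For hyperbolic manifolds this is answered by potential theory, and we prove that the same answer holds over moduli space. Give $\T$ any $G$-invariant Riemannian metric that is bi-Lipschitz to the Teichm\"uller metric, for instance McMullen's metric \cite{McM} or the K\"ahler--Einstein metric \cite{LSY}. Our main result is the following.

\begin{theorem}\label{main}
Let $H$ be any subgroup of $G$. If Brownian motion on $H\bs\T$ is recurrent, then the Teichm\"uller flow on $H\bs\Q^1$ is conservative and ergodic. If it is transient, then the flow is completely dissipative, and in particular it is not ergodic.
\end{theorem}

The proof also gives a combinatorial criterion: the flow is ergodic if and only if an explicit random walk on $H\bs G$ is recurrent. The steps of this walk are generators of $G$ and powers of Dehn twists, an $n$-th power having probability proportional to $1/n^2$. This settles the case of regular covers.

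\begin{corollary}\label{regular}
Let $H$ be a normal subgroup of a finite index subgroup $\Gamma$ of $G$. The Teichm\"uller flow on $H\bs\Q^1$ is ergodic if and only if one of the following holds:
\begin{enumerate}
\item $\Gamma/H$ is finite or virtually $\Z$;
\item $\Gamma/H$ is virtually $\Z^2$, and every Dehn twist has a non-zero power in $H$.
\end{enumerate}
\end{corollary}

For example, the pure mapping class group of a punctured sphere is generated by Dehn twists. So over the moduli space of spheres with $p\geqslant5$ labeled points, the flow is ergodic for every $\Z$-cover and for no $\Z^2$-cover.

\subsection{Negatively curved spaces:}
For hyperbolic manifolds, the equivalence between ergodicity of the geodesic flow and recurrence of Brownian motion is due to Hopf and Tsuji in dimension two, and to Sullivan \cite{Sul} in general. Abelian covers were studied by Rees \cite{Ree}. The effect of cusps appears in her work, and in that of Lyons and McKean \cite{LM} and of Aaronson and Denker \cite{AD}. In variable negative curvature, Guivarc'h \cite{Gui} studied regular covers of compact manifolds, and Kaimanovich \cite{Kai} proved a version of Sullivan's theorem for the harmonic invariant measure.

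In constant curvature, the Green function of the universal cover is comparable at large distances to the general term of the Poincar\'e series. We have no such pointwise comparison on $\T$, so we compare Dirichlet energies instead. The action of $SL(2,\R)$ gives an energy estimate along Teichm\"uller discs, and a commutator identity in period coordinates spreads it to the remaining directions.

\subsection{Outline of the paper:}
Section~\ref{Teich} recalls period coordinates and the Hodge norm. Section~\ref{Walk} defines the walk on cosets and states the full form of Theorem~\ref{main}. Section~\ref{Weights} contains the estimate for $SL(2,\R)$ on which both directions of the proof rest. Section~\ref{Torus} describes the case of the torus as a guide. In Section~\ref{Orbit} we bound stable derivatives of orbit integrals, and in Section~\ref{Ergodic} we show that the flow over a recurrent cover is ergodic. The converse occupies the next three sections: Section~\ref{Comm} proves the commutator estimate, Section~\ref{Cyl} constructs the charts in which it detects large twists, and Section~\ref{Product} passes from cosets back to $H\bs\T$. Section~\ref{End} completes the proofs.

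\section{Background on quadratic differentials}\label{Teich}

\subsection{Period coordinates:}
Let $\Q$ be the space of marked quadratic differentials that have simple zeros, and a simple pole at each puncture. It is the complement of a proper analytic subset of the cotangent bundle of $\T$, so it is connected. From now on $\Q^1$ denotes its subset of area one; this discards only a null set.

For $q\in\Q$, the form $\sqrt q$ is defined on a double cover of $\Sigma$ branched at the zeros and poles. Write its cohomology class as $\xi+i\eta$. The classes $\xi$ and $\eta$ lie in the anti-invariant real cohomology of the cover, which has dimension $2m$, and $(\xi,\eta)$ are local coordinates on $\Q$. A change of coordinates applies the same volume preserving linear map to $\xi$ and to $\eta$. Lebesgue measure in these coordinates is the Masur--Veech measure $\lambda$. It induces a measure on $\Q^1$, for which $G\bs\Q^1$ has finite volume \cite{Mas1,Vee}.

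The Teichm\"uller flow is $\phi_t(\xi,\eta)=(e^t\xi,e^{-t}\eta)$. It is part of a measure preserving action of $SL(2,\R)$, which commutes with $G$ and is generated by the vector fields
\[
A=\xi\cdot\partial_\xi-\eta\cdot\partial_\eta,\qquad U=\eta\cdot\partial_\xi,\qquad V=\xi\cdot\partial_\eta .
\]
The field $\Theta=V-U$ generates rotations. Rotation by $\pi$ acts trivially.

\subsection{The Hodge norm:}
The Hodge norm $\|\delta\|_q$ of a real class $\delta$ is the least $L^2$ norm of a closed form representing it. We normalize this norm and the intersection form so that $\|\xi\|_q^2=\|\eta\|_q^2=\xi\wedge\eta$ is the area of $q$. Then $|\delta\wedge\delta'|\leqslant\|\delta\|_q\|\delta'\|_q$.

The \emph{stable vectors} at $q\in\Q^1$ are the vectors $\delta\cdot\partial_\eta$ with $\xi\wedge\delta=0$. The flow preserves them. Let $\theta_t(q)$ be the norm of $d\phi_t$ on stable vectors, that is, the maximum of $e^{-t}\|\delta\|_{\phi_tq}/\|\delta\|_q$ over these $\delta$. It is continuous, $G$-invariant and submultiplicative along orbits. The next fact is due to Forni \cite{For}.

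\begin{lemma}\label{contract}
For all $q\in\Q^1$ and $t>0$ we have $\theta_t(q)<1$.
\end{lemma}

\begin{proof}
Let $a\,dx+b\,dy$ be the harmonic representative of $\delta\neq0$ in the flat coordinates of $q$. Using the same form on $\phi_tq$ gives
\[
e^{-2t}\|\delta\|^2_{\phi_tq}\leqslant\int (e^{-4t}a^2+b^2).
\]
This is less than $\|\delta\|_q^2$ unless $a=0$. In that case $b$ is constant, because $a-ib$ is holomorphic. Then $\delta$ is a non-zero multiple of $\eta$, so $\xi\wedge\delta\neq0$.
\end{proof}

\subsection{Covers:}
Fix $H<G$ and put $X=H\bs\Q^1$. Smooth functions on a quotient by $H$ are smooth $H$-invariant functions upstairs. Measures on the quotient are normalized so that the integral of $\sum_{h\in H}f\circ h$ equals the integral of $f$ upstairs. We write $a\lesssim b$ if $a\leqslant Cb$, where $C$ may depend on choices that have been fixed.

Let $\vol$ be the image on $\T$ of the measure on $\Q^1$. The Masur--Veech measure is a multiple of the Liouville measure of the cotangent bundle \cite{Mas2}. So $\vol$ is comparable to the volume of any Riemannian metric bi-Lipschitz to the Teichm\"uller metric. McMullen \cite{McM} constructed such a metric with bounded curvature. Hence Teichm\"uller balls of a given radius have uniformly bounded volume.

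\section{Random walks on cosets}\label{Walk}

For a finitely supported function $u$ on $H\bs G$ and $\gamma\in G$, put $\nabla_\gamma u(x)=u(x\gamma)-u(x)$. In $\ell^2(H\bs G)$ we have
\begin{equation}\label{triangle}
\|\nabla_{\gamma\gamma'}u\|\leqslant\|\nabla_\gamma u\|+\|\nabla_{\gamma'}u\|,\qquad \|\nabla_{\gamma^{-1}}u\|=\|\nabla_\gamma u\|.
\end{equation}
Choose a finite generating set $S$ of $G$, and a finite set $\mathcal C$ of representatives of the $G$-orbits of essential simple closed curves. Let $D_c$ be the Dehn twist about $c$, and define
\[
\E(u)=\sum_{s\in S}\|\nabla_su\|^2+\sum_{c\in\mathcal C}\sum_{n\geqslant1}\frac1{n^2}\|\nabla_{D_c^n}u\|^2 .
\]
By \eqref{triangle}, other choices change $\E$ by a bounded factor. Up to a constant, $\E$ is the Dirichlet form of a symmetric random walk on $H\bs G$, which we call the \emph{coset walk}.

By the Dirichlet principle \cite{Woe}, the coset walk is recurrent if and only if there are finitely supported functions that equal $1$ at a given coset and have arbitrarily small energy $\E$. Such functions tend to $1$ pointwise. After doubling and truncating them, we may assume that they take values in $[0,1]$ and equal $1$ on any given finite set.

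We call $H\bs\T$ \emph{parabolic} if, for each compact subset, there are compactly supported Lipschitz functions $F:H\bs\T\to[0,1]$ that equal $1$ on it and have $\int\|dF\|^2\,d\vol$ arbitrarily small. Here $\|dF\|$ is measured in the Teichm\"uller metric. For each of the Riemannian metrics in the introduction, this is the usual capacity criterion for recurrence of Brownian motion \cite{Gri}. So Theorem~\ref{main} is contained in the following statement.

\begin{theorem}\label{full}
For any subgroup $H$ of $G$, the following are equivalent:
\begin{enumerate}
\item the Teichm\"uller flow on $X$ is conservative and ergodic;
\item the Teichm\"uller flow on $X$ is not completely dissipative;
\item the coset walk on $H\bs G$ is recurrent;
\item $H\bs\T$ is parabolic.
\end{enumerate}
\end{theorem}

\section{The $SL(2,\R)$ setup}\label{Weights}

A function $\Phi\in L^2(X)$ is an orthogonal sum of components $\Phi_k$, indexed by the even integers, with $\Theta\Phi_k=ik\Phi_k$. We call $k$ the weight. The next lemma bounds all components except the rotation invariant one. It uses the familiar recursion given by the raising and lowering operators; compare \cite{GK,FF}.

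\begin{lemma}\label{weights}
Let $\Phi$ be a real, smooth, compactly supported function on $X$. Suppose that $-\langle A\Phi,\Phi_0\rangle\leqslant M$ with $M\geqslant0$. Then for all $k\neq0$,
\[
\|\Phi_k\|\leqslant\sqrt M+\|A\Phi\|+2\|V\Phi\|.
\]
\end{lemma}

\begin{proof}
Put $B=U+V=2V-\Theta$ and $E_\pm=A\pm iB$. We have $[\Theta,A]=-2B$ and $[\Theta,B]=2A$, so $E_\pm$ changes the weight by $\pm2$. The formal adjoint of $E_+$ is $-E_-$. Write $a=A\Phi$ and $v=V\Phi$. Taking components in $E_\pm\Phi=a\pm2iv\mp i\Theta\Phi$ gives
\[
E_+\Phi_k=(k+2)\Phi_{k+2}+(a+2iv)_{k+2},\qquad E_-\Phi_{k+2}=-k\Phi_k+(a-2iv)_k .
\]
The equality $\langle E_+\Phi_k,\Phi_{k+2}\rangle=-\langle\Phi_k,E_-\Phi_{k+2}\rangle$ becomes
\begin{equation}\label{recursion}
(k+2)\|\Phi_{k+2}\|^2=k\|\Phi_k\|^2-\langle\Phi_k,a-2iv\rangle-\langle a+2iv,\Phi_{k+2}\rangle .
\end{equation}
Put $b_k=\|\Phi_k\|$ and $\kappa=\|a\|+2\|v\|$. Take $k=0$. Since $\Phi_0$ and $v$ are real, the real part of \eqref{recursion} gives $2b_2^2\leqslant M+\kappa b_2$. So $b_2\leqslant\sqrt M+\kappa$. For $k\geqslant2$ we get
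\[
(k+2)b_{k+2}^2\leqslant kb_k^2+\kappa(b_k+b_{k+2}),
\]
which implies $b_{k+2}\leqslant\max(b_k,\kappa)$. Finally $b_{-k}=b_k$, because $\Phi$ is real.
\end{proof}

\section{The example of the torus}\label{Torus}

This section is not used in the proofs. For the torus, Teichm\"uller space is the upper half plane, and the equivalence of (1), (2) and (4) in Theorem~\ref{full} is classical.

The weights in (3) come from the cusp. Cut the horoball $\{\operatorname{Im}\zeta\geqslant1\}$ into the layers $2^j\leqslant\operatorname{Im}\zeta\leqslant2^{j+1}$. In layer $j$, a twist $\zeta\mapsto\zeta+n$ with $n$ of order $2^j$ moves points a bounded distance. Each point of this layer lies in about $2^j$ translates of a given unit ball, so each translate should be counted with weight $2^{-j}$. Sharing this weight among the twists of order $2^j$ gives $1/n^2$ to each.

In period coordinates a flat torus is a pair of vectors $(z,w)\in\C^2$. The twist is $(z,w)\mapsto(z,w+z)$, and the map $(z,w)\mapsto(z/\sqrt2,\sqrt2\,w)$ carries each layer to the next. This map preserves volume and commutes with $SL(2,\R)$, so an estimate in one layer holds in all of them. We shall use the same map on a cylinder inside $\Sigma$.

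The difference is that for the torus the orbits of $SL(2,\R)$ are open. In general they have codimension $4m-4$ in $\Q^1$, and Lemma~\ref{weights} gives no direct information across them.

\section{Orbit integrals}\label{Orbit}

\begin{lemma}\label{stable}
Let $f$ be smooth and compactly supported on $X$. There is a bounded integrable function $W$ on $X$ with the following property. For every compactly supported measurable $\omega:[0,\infty)\to[0,1]$, the derivative of $\int_0^\infty\omega(t)f\circ\phi_t\,dt$ along a unit stable vector at $q$ is at most $W(q)$ in absolute value.
\end{lemma}

\begin{proof}
Let $K$ be the support of $f$. We take for $W$ a large multiple of
\[
\int_0^\infty\theta_t(q)\,1_K(\phi_tq)\,dt .
\]
Let $\bar K$ be the image of $K$ in $G\bs\Q^1$, and let $r(q,t)$ be the time that the projected orbit of $q$ spends in $\bar K$ during $[0,t]$. By Lemma~\ref{contract} there is $c>0$ with $\theta_1\leqslant e^{-c}$ on $\bar K$. The interval $[0,t]$ contains at least $r(q,t)-1$ non-overlapping unit intervals that begin at a visit to $\bar K$. So $\theta_t(q)\leqslant e^{c-cr(q,t)}$, and
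\[
\int_0^\infty\theta_t(q)\,1_{\bar K}(\phi_tq)\,dt\leqslant e^c\int_0^\infty e^{-cr}\,dr .
\]
Thus $W$ is bounded. The sum of $1_K$ over the fibers of $X\to G\bs\Q^1$ is at most a multiple of $1_{\bar K}$, and $\theta_t$ is $G$-invariant. So the same inequality bounds the sum of $W$ over these fibers. Since $G\bs\Q^1$ has finite volume, $W$ is integrable.
\end{proof}

Now fix a non-zero smooth function $\tilde f\geqslant0$ on $\Q^1$ that is rotation invariant and has compact support. Put $f=\sum_{h\in H}\tilde f\circ h$. Countably many of the sets $\{f>0\}$ obtained in this way cover $X$. For $L\geqslant1$ define
\[
Z_L=\int_0^L\Big(1-\frac tL\Big)f\circ\phi_t\,dt,\qquad f_L=\frac1L\int_0^Lf\circ\phi_t\,dt,\qquad I_L=\langle f,Z_L\rangle .
\]
The functions $Z_L$ are smooth and compactly supported, and they increase to $Z_\infty=\int_0^\infty f\circ\phi_t\,dt$. Up to a null set, a point of $\{f>0\}$ lies in the conservative part of the flow exactly when $Z_\infty$ is infinite there. \emph{All implied constants below are independent of $L$.}

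Integration by parts and the identity $V(f\circ\phi_t)=e^{-2t}(Vf)\circ\phi_t$ give
\begin{equation}\label{AV}
AZ_L=f_L-f,\qquad\|AZ_L\|\leqslant2\|f\|,\qquad\|VZ_L\|\leqslant\tfrac12\|Vf\| .
\end{equation}
Since $f_L$ and $Z_L$ are non-negative and $f$ is rotation invariant, $-\langle AZ_L,(Z_L)_0\rangle\leqslant I_L$. By Lemma~\ref{weights},
\begin{equation}\label{Zk}
\sup_{k\neq0}\|(Z_L)_k\|\lesssim\sqrt{I_L+1}.
\end{equation}

\section{Ergodicity over parabolic covers}\label{Ergodic}

\begin{proposition}\label{conservative}
If $H\bs\T$ is parabolic, then the flow on $X$ is conservative.
\end{proposition}

\begin{proof}
Put $\Phi=1-e^{-Z_L}$, which is smooth, compactly supported, and takes values in $[0,1]$. We have $A\Phi=e^{-Z_L}(f_L-f)$, so $-\langle A\Phi,\Phi_0\rangle\leqslant\int f$. The norms of $A\Phi$ and $V\Phi$ are bounded by \eqref{AV}. So Lemma~\ref{weights} gives $\|\Phi_{\pm2}\|\lesssim1$.

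Let $F:H\bs\T\to[0,1]$ be Lipschitz, compactly supported, and equal to $1$ on the projection of the support of $f$. Regard it as a function on $X$. Then $AF(q)$ is the value of $dF$ on the unit tangent vector of the geodesic defined by $q$. Rotating $q$ through an angle turns this vector through twice that angle in its complex line. So $AF$ has only the weights $\pm2$, and $|AF|\leqslant\|dF\|$. From $\langle A\Phi,F\rangle=-\langle\Phi,AF\rangle$ we get
\[
\int_Xfe^{-Z_L}\leqslant\int_XFf_Le^{-Z_L}+C\Big(\int\|dF\|^2\,d\vol\Big)^{1/2},
\]
where $C$ does not depend on $F$ or $L$.

Let $L\to\infty$. The functions $f_Le^{-Z_L}$ are uniformly bounded. They tend to zero pointwise, because $f_L\to0$ where $Z_\infty$ is finite and $e^{-Z_L}\to0$ elsewhere. Since $F$ is integrable, the first term on the right tends to zero. The second can be made arbitrarily small by parabolicity. So $\int fe^{-Z_\infty}=0$, which means that $Z_\infty=\infty$ almost everywhere on $\{f>0\}$. This holds for every choice of $\tilde f$.
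\end{proof}

\begin{proposition}\label{hopf}
If the flow on $X$ is conservative, then it is ergodic.
\end{proposition}

\begin{proof}
We use Hopf's argument. Let $f_2\geqslant0$ be smooth and compactly supported, with $O=\{f_2>0\}$ connected, and let $f_1$ be smooth with compact support in $O$. By the ratio ergodic theorem,
\[
\int_0^Lf_1\circ\phi_t\,dt\Big/\int_0^Lf_2\circ\phi_t\,dt
\]
converges almost everywhere on $O$, to the same limit $\ell$ for $L\to+\infty$ and for $L\to-\infty$. The denominators diverge almost everywhere on $O$.

Extend all functions to $\Q$ by scale invariance, and work in a small product box in period coordinates. After scaling and flowing for a bounded time, two points of the box with the same $\xi$ are joined by a path tangent to stable vectors. By Lemma~\ref{stable}, their forward integrals differ by a bounded amount. So $\ell$ agrees almost everywhere in the box with a function of $\xi$. Rotation by $\pi/2$ reverses time and exchanges the roles of $\xi$ and $\eta$, so $\ell$ also agrees with a function of $\eta$. Hence $\ell$ is locally constant almost everywhere, and so it is constant on $O$.

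It follows that $\int_Ef_1=\ell\int_Ef_2$ for every invariant set $E$. Comparing with $E=X$ and varying $f_1$ shows that $1_E$ is almost everywhere constant on $O$. Since $X$ is connected, $E$ is null or conull.
\end{proof}

\section{The commutator estimate}\label{Comm}

Extend $Z_L$ to $H\bs\Q$ by scale invariance. A \emph{shell} is the set of differentials whose area lies in a fixed compact subinterval of $(0,\infty)$. The bounds of Section~\ref{Orbit} hold on any shell, with other constants.

Any vector $\delta\cdot\partial_\eta$ is a sum of a vector with $\xi\wedge\delta=0$ and a multiple of $\eta\cdot\partial_\eta$, both of norm at most $2\|\delta\|_q$. On scale invariant functions, $\eta\cdot\partial_\eta$ acts as $-A/2$. The function $W$ of Lemma~\ref{stable} is in $L^2$. Together with \eqref{AV}, this shows that on a shell in $H\bs\Q$,
\begin{equation}\label{eta}
\int\sup_{\|\delta\|_q\leqslant1}|\delta\cdot\partial_\eta Z_L|^2\,d\lambda(q)\lesssim1 .
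\end{equation}

We reach the $\xi$ directions by taking commutators with $U$, in the manner of H\"ormander \cite{Hor}. For a smooth vector field $Y=a\cdot\partial_\xi+b\cdot\partial_\eta$, put
\[
Y'=a\cdot\partial_\eta,\qquad\sigma=\dv Y',\qquad\beta=b+Ua,\qquad|Y|_*=|\sigma|+|\Theta^2\sigma|+\|\beta\|_q .
\]
These are independent of the choice of period coordinates, and $\sigma$ and $\beta$ are linear in $Y$. A direct computation gives
\begin{equation}\label{bracket}
Y=[Y',U]+\beta\cdot\partial_\eta .
\end{equation}

\begin{lemma}\label{field}
For smooth vector fields $Y$ on $H\bs\Q$ with compact support in a fixed shell,
\[
\Big|\int Z_L\dv Y\Big|\lesssim\sqrt{I_L+1}\,\Big(\int|Y|_*^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $Z=Z_L$. The field $U=V-\Theta$ has divergence zero, so \eqref{bracket} gives
\[
-\int Z\dv Y=\int YZ=\int\sigma\,\Theta Z-\int\sigma\,VZ+\int\beta\cdot\partial_\eta Z .
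\]
The last two terms are controlled by \eqref{AV} and \eqref{eta}. The first is at most
\[
\sum_{k\neq0}|k|\,\|\sigma_k\|\,\|Z_k\|\leqslant\sup_{k\neq0}\|Z_k\|\,\Big(\sum_{k\neq0}k^{-2}\Big)^{1/2}\|\Theta^2\sigma\|
\]
in absolute value, and \eqref{Zk} applies.
\end{proof}

For a smooth compactly supported function $\rho$ on $\Q$, define a finitely supported function on $H\bs G$ by
\[
Z_L[\rho](H\gamma)=\int_\Q Z_L(\gamma q)\rho(q)\,d\lambda(q).
\]
Note that $\nabla_\gamma Z_L[\rho]=Z_L[\gamma_*\rho-\rho]$.

\begin{proposition}\label{family}
Let $Y_0,Y_1,\dots$ be smooth compactly supported vector fields in a fixed shell of $\Q$. Suppose that for some $C_0$,
\begin{equation}\label{overlap}
\sup_j\int_\Q|Y_j|_*\leqslant C_0,\qquad\sup_q\sum_{j\geqslant0}\sum_{\gamma\in G}2^{-j}|Y_j|_*(\gamma^{-1}q)\leqslant C_0 .
\end{equation}
Then $\sum_j2^{-j}\|Z_L[\dv Y_j]\|^2\lesssim C_0^2(I_L+1)$.
\end{proposition}

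\begin{proof}
Let $e_j$ be finitely supported real functions on $H\bs G$, almost all of them zero. The field
\[
Y=\sum_j\sum_{\gamma\in G}2^{-j}e_j(H\gamma)\,\gamma_*Y_j
\]
is $H$-invariant. By Cauchy--Schwarz and the second bound in \eqref{overlap},
\[
|Y|_*^2(q)\leqslant C_0\sum_{j,\gamma}2^{-j}e_j(H\gamma)^2\,|Y_j|_*(\gamma^{-1}q).
\]
The integral of the right side over $H\bs\Q$ is at most $C_0^2\sum_j2^{-j}\|e_j\|^2$. On the other hand, $\int Z_L\dv Y=\sum_j2^{-j}\langle e_j,Z_L[\dv Y_j]\rangle$. The claim follows from Lemma~\ref{field} by duality.
\end{proof}

Since $\Q$ is connected, a smooth compactly supported function of integral zero is the divergence of a compactly supported field. A single field satisfies \eqref{overlap} by proper discontinuity. So for any two fixed smooth compactly supported probability densities $\rho$ and $\rho'$ on $\Q$,
\begin{equation}\label{thick}
\|Z_L[\rho]-Z_L[\rho']\|^2\lesssim I_L+1 .
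\end{equation}

\section{Construction of differentials with a long cylinder}\label{Cyl}

Estimate \eqref{thick} controls the part of $\E$ that comes from generators. For the twists we need a sequence of charts going out the cusp. Fix $c\in\mathcal C$ and write $D=D_c$.

\subsection{The construction:}
We use a standard surgery of flat surfaces; compare \cite{MZ}. Pinch $c$ to a node. This leaves one or two punctured surfaces. Since $m\geqslant2$, at most one of them is a thrice punctured sphere, and such a sphere has only one puncture coming from the node. On each of the other components choose a quadratic differential with simple zeros and with simple poles at all punctures; on a once punctured torus choose a flat metric. Let these differentials vary in a small ball $\mathcal B\subset\C^{2m-2}$ of period coordinates. For small $\epsilon>0$, put
\[
\Omega=\{(y,z,w)\in\mathcal B\times\C^2:\ 0<|z|<\epsilon,\ |\arg z|<1,\ 1<\operatorname{Im}(\bar zw)<2\}.
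\]
Given $(y,z,w)\in\Omega$, cut a slit with holonomy $z/2$ from each side of the node in the flat components. Each slit opens to a boundary circle of length $|z|$. Take the cylinder in $\C/\Z z$ bounded by the lines through $0$ and $w$ parallel to $z$. Glue it to these circles, placing the far ends of the slits at $0$ and $w$. If one side of the node is a thrice punctured sphere, we instead fold the corresponding boundary circle in half at $0$ or $w$, which creates two simple poles.

A slit at a simple pole removes the pole and creates one simple zero. A slit in a torus creates two simple zeros. As $\Omega$ is contractible, we can mark the resulting surfaces continuously so that the core of the cylinder is $c$. This defines a map $\Psi:\Omega\to\Q$, with image in a shell. Locally, the periods of $\Psi(y,z,w)$ are given by an invertible linear map with real coefficients applied to $(y,z,w)$. So $(y,z,w)$ serve as period coordinates. Define volume preserving maps of $\Omega$ into itself by
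\[
\Lambda(y,z,w)=(y,z/\sqrt2,\sqrt2\,w),\qquad\tau_t(y,z,w)=(y,z,w+tz),
\]
and put $\Psi_j=\Psi\circ\Lambda^j$. After replacing $D$ by its inverse if necessary, $D\circ\Psi=\Psi\circ\tau_1$. Therefore
\begin{equation}\label{twist}
D^n\circ\Psi_j=\Psi_j\circ\tau_{n/2^j}.
\end{equation}

\begin{lemma}\label{charts}
For each compact set $\Omega_0\subset\Omega$ there is a constant $C$ such that:
\begin{enumerate}
\item for all $j$ and all $x\in\Omega_0$, the derivative of $\Psi_j$ at $x$ takes real unit vectors to classes of Hodge norm at most $C$;
\item for each $q\in\Q$, the number of pairs $(\gamma,x)\in G\times\Omega_0$ with $\gamma\Psi_j(x)=q$ is at most $C2^j$, and it is non-zero for at most $C$ values of $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x'$ lie in a ball of small fixed radius about $x$. The flat surfaces $\Psi_j(x)$ and $\Psi_j(x')$ are related by a map that respects the singularities, varies continuously with $x'$ starting from the identity, and is bi-Lipschitz uniformly in $j$. Indeed, on the cylinder we use the affine map, whose linear part does not depend on $j$. On the other components we use a piecewise affine map, and correct it so that it takes each slit linearly to the new slit. The correction takes place in a disc of radius comparable to the slit, and after rescaling this disc it does not depend on $j$.

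Pulling back the real part of the square root of $\Psi_j(x')$ shows that the class $\xi(\Psi_j(x'))$ has bounded Hodge norm at $\Psi_j(x)$. This class is linear in the real part of $x'$, which ranges over a ball of fixed radius. This proves (1).

(2) For bounded $j$ this follows from compactness and proper discontinuity. The cylinder of $\Psi_j(x)$ is a maximal cylinder, and its modulus is comparable to $2^j$. Cylinders of modulus greater than $1$ cannot cross, so for large $j$ it corresponds to one of at most $m$ cylinders of $q$. Choose one. It determines $j$, $z$, and $w$ modulo $z$, each up to a bounded number of choices. Sewing up the slits recovers the other components without their markings, and hence determines $y$ up to a bounded number of choices. There remain $\lesssim2^j$ choices for $w$. Finally, $\gamma$ is determined up to the stabilizer of $q$, which has bounded order.
\end{proof}

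\subsection{The energy estimate for powers of a Dehn twist:}

\begin{proposition}\label{twists}
Fix a smooth compactly supported probability density $\rho$ on $\Q$, and let $u=Z_L[\rho]$. Then
\[
\sum_{n\geqslant1}\frac1{n^2}\|\nabla_{D^n}u\|^2\lesssim I_L+1 .
\]
\end{proposition}

\begin{proof}
Fix a smooth compactly supported probability density $\psi$ on $\Omega$. Let $\rho_j$ be its push-forward by $\Psi_j$, and put $u_j=Z_L[\rho_j]$. The functions $\Lambda_*\psi-\psi$ and $(\tau_t)_*\psi-\psi$, for $1\leqslant t\leqslant2$, are divergences of vector fields that are supported in one compact set $\Omega_0$ and have uniformly bounded derivatives of each order.

For each $j$ choose one of these fields, and let $Y_j$ be its push-forward by $\Psi_j$, summed over preimages. Linear maps with real coefficients commute with $U$, with $\Theta$, and with the formation of $\sigma$ and $\beta$. So by Lemma~\ref{charts}(1), $|Y_j|_*(q)$ is at most a constant times the number of preimages of $q$ in $\Omega_0$. The Jacobian of $\Psi_j$ is a constant independent of $j$, which gives the first bound in \eqref{overlap}. Lemma~\ref{charts}(2) gives the second. The constants do not depend on which fields were chosen. By Proposition~\ref{family} and \eqref{twist},
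\begin{equation}\label{tower}
\sum_{j\geqslant0}2^{-j}\Big(\|u_{j+1}-u_j\|^2+\max_{2^j\leqslant n<2^{j+1}}\|\nabla_{D^n}u_j\|^2\Big)\lesssim I_L+1 .
\end{equation}
By Cauchy--Schwarz, $\|u_j-u_0\|^2\lesssim\sum_{i<j}2^{(j-i)/2}\|u_{i+1}-u_i\|^2$. Multiply by $2^{-j}$ and sum over $j$. With \eqref{tower}, and \eqref{thick} for $u-u_0$, this gives
\begin{equation}\label{hardy}
\sum_{j\geqslant0}2^{-j}\|u_j-u\|^2\lesssim I_L+1 .
\end{equation}
For $2^j\leqslant n<2^{j+1}$ we use $\|\nabla_{D^n}u\|\leqslant\|\nabla_{D^n}u_j\|+2\|u_j-u\|$. The sum of $1/n^2$ over this range is at most $2^{-j}$, so \eqref{tower} and \eqref{hardy} give the result.
\end{proof}

\section{Product regions}\label{Product}

Choose a pants decomposition $P$ from each of the finitely many $G$-orbits, together with Fenchel--Nielsen coordinates $(\ell_i,t_i)$. We normalize these so that the Dehn twist $D_i$ about the $i$-th curve adds $1$ to $t_i$. For $n\in\Z^m$ put $D_P^n=\prod_iD_i^{n_i}$. For $j\in\Z_{\geqslant0}^m$, let $o_{P,j}$ be the point of $\T$ with $\ell_i=2^{-j_i}$ and $t_i=0$, and put $|j|=\sum_ij_i$.

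We recall Minsky's product region theorem \cite{Min}. Consider the region of $\T$ where all components of a multicurve are shorter than a small constant. Fenchel--Nielsen coordinates map it to the product of the Teichm\"uller space of the complement with one hyperbolic plane for each component, with coordinates $(t_i,1/\ell_i)$. The theorem says that, for the supremum metric on the product, this map changes distances by a bounded additive error. We use two standard consequences.

\begin{lemma}\label{net}
\begin{enumerate}
\item There is $R$ such that for each $x\in\T$ one can find $\gamma$, $P$ and $j$ with $d(x,\gamma D_P^no_{P,j})\leqslant R$ whenever $0\leqslant n_i<2^{j_i}$ for all $i$.
\item For each $R'$ there are a constant $C$ and a finite set $\mathcal F\subset G$ with the following property. If $d(o_{P,j},\gamma o_{P',j'})\leqslant R'$, then $j'$ is within $C$ of a permutation of $j$, and $\gamma\in D_P^n\mathcal F$ for some $n$ with $|n_i|\leqslant C2^{j_i}$.
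\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take a pants decomposition of $x$ of bounded length, by Bers' theorem. Choose $\gamma$ so that it is $\gamma P$ and the twist coordinates of $\gamma^{-1}x$ lie in $[0,1]$, and choose $2^{-j_i}$ comparable to its lengths. The product region theorem gives the bound.

For (2), Wolpert's inequality shows that lengths at the two points are comparable. So each curve of $P$ with $j_i$ large belongs to $\gamma P'$, with comparable length, and the remaining curves of both decompositions have length bounded below. This gives the claim about $j'$. Complete $P'$ to a marking by fixed transversals, and apply the product region theorem to the common short curves. On their complement, the image of this marking under $\gamma$ is short at a point of a fixed compact set, so there are finitely many possibilities for it. About the $i$-th short curve it twists $\lesssim2^{j_i}$ times. Removing these twists leaves finitely many possible markings, and a marking has finite stabilizer.
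\end{proof}

\begin{proposition}\label{extend}
If the coset walk is recurrent, then $H\bs\T$ is parabolic.
\end{proposition}

\begin{proof}
Let $u:H\bs G\to[0,1]$ have finite support. To a triple $a=(\gamma,P,j)$ attach the point $x_a=\gamma o_{P,j}$, the weight $w_a=2^{-|j|}$ and the value $u_a=u(H\gamma)$. Put $\chi_a(x)=\min(1,\max(0,R+1-d(x,x_a)))$, and define an $H$-invariant function on $\T$ by
\[
F=\sum_aw_a\chi_au_a\Big/\sum_aw_a\chi_a .
\]
The denominator is at least $1$ by Lemma~\ref{net}(1). By Lemma~\ref{net}(2), the triples with $d(x,x_a)\leqslant R+1$ are finite in number and have bounded total weight. So for almost every $x$,
\[
F(x)^2\lesssim\sum_aw_au_a^2,\qquad\|dF(x)\|^2\lesssim\sum_{a,b}w_aw_b|u_a-u_b|^2,
\]
where the sums run over these triples. Integrate over $H\bs\T$, using that balls of radius $R+1$ have bounded volume. The first inequality shows that $F\in L^2$. The second, with Lemma~\ref{net}(2), gives
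\[
\int\|dF\|^2\,d\vol\lesssim\sum_{P,j}4^{-|j|}\sum_{|n_i|\leqslant C2^{j_i}}\ \sum_{\gamma\in\mathcal F}\|\nabla_{D_P^n\gamma}u\|^2 .
\]
By \eqref{triangle}, each summand is $\lesssim\E(u)+\sum_i\|\nabla_{D_i^{n_i}}u\|^2$. For given $j$, the number of vectors $n$ is $\lesssim2^{|j|}$, and the number with $n_i=k$ is $\lesssim2^{|j|-j_i}$. So the total coefficient of $\E(u)$ is bounded, and that of $\|\nabla_{D_i^k}u\|^2$ is
\[
\lesssim\sum_{j\,:\,C2^{j_i}\geqslant|k|}2^{-|j|-j_i}\lesssim\frac1{k^2}.
\]
Each $D_i$ is conjugate to some $D_c$ with $c\in\mathcal C$. Hence $\int\|dF\|^2\,d\vol\lesssim\E(u)$.

If $u=1$ on a large enough finite set, then $F=1$ on a given compact subset of $H\bs\T$. By recurrence, we can also make $\E(u)$ as small as we like. Finally, $H\bs\T$ is complete and $F\in L^2$. So multiplying $F$ by a cut-off function with small Lipschitz constant gives it compact support, and increases its energy by an arbitrarily small amount.
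\end{proof}

\section{The ergodic covers}\label{End}

\subsection{Proof of Theorem~\ref{full}:}
Clearly (1) implies (2). Proposition~\ref{extend} shows that (3) implies (4), and Propositions~\ref{conservative} and~\ref{hopf} show that (4) implies (1).

Assume (2). Choose $\tilde f$ in Section~\ref{Orbit} so that $\{f>0\}$ meets the conservative part in a set of positive measure. Then $I_L\to\infty$ by monotone convergence. Let $\rho$ be a probability density on $\Q$ obtained by multiplying $\tilde f$ by a smooth compactly supported function of the area, and put $u_L=Z_L[\rho]$. The value of $u_L$ at the trivial coset is a fixed positive multiple of $I_L$. On the other hand, \eqref{thick} and Proposition~\ref{twists} give $\E(u_L)\lesssim I_L+1$. Therefore
\[
\E\big(u_L/u_L(H)\big)\lesssim\frac{I_L+1}{I_L^2}\longrightarrow0,
\]
and the coset walk is recurrent. This proves Theorem~\ref{full}, and with it Theorem~\ref{main}. \qed

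\subsection{Proof of Corollary~\ref{regular}:}
The group $\Gamma/H$ acts freely on $H\bs G$ from the left, with finitely many orbits, and it commutes with the right action of $G$. If the coset walk is recurrent, then so is the Schreier graph of $H\bs G$ with respect to $S$, whose energy is smaller. This graph has bounded degree and is quasi-isometric to $\Gamma/H$, so $\Gamma/H$ is a recurrent group. By Varopoulos' theorem \cite[Theorem 3.24]{Woe}, a finitely generated recurrent group is virtually $\Z^d$ with $d\leqslant2$. It remains to decide these cases. Shrinking $\Gamma$, we may assume that $\Gamma/H=\Z^d$. The case $d=0$ is clear.

Choose a $\Z^d$-equivariant map $\pi:H\bs G\to\Z^d$. It has finite fibers. For each $\gamma$, the displacement $\pi(x\gamma)-\pi(x)$ depends only on the $\Z^d$-orbit of $x$. It follows that $|\pi(xD_c^n)-\pi(x)|\lesssim n$. Below, $\hat\varphi$ is the Fourier transform of a finitely supported function $\varphi$ on $\Z^d$, and $|\vartheta|$ is the distance to zero in the dual torus.

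\subsubsection{Case 1: $d=1$.}
By Plancherel's theorem,
\[
\E(\varphi\circ\pi)\lesssim\int\sum_{n\geqslant1}\frac{\min(1,n^2|\vartheta|^2)}{n^2}\,|\hat\varphi(\vartheta)|^2\,d\vartheta\lesssim\int|\vartheta|\,|\hat\varphi(\vartheta)|^2\,d\vartheta .
\]
Since $1/|\vartheta|$ is not integrable, the last integral can be made arbitrarily small with $\varphi(0)=1$. So the walk is recurrent.

\subsubsection{Case 2: $d=2$, and every Dehn twist has a non-zero power in $H$.}
Now all orbits of each $D_c$ on $H\bs G$ are finite. Their sizes are bounded, since there are finitely many $\Z^2$-orbits. So the displacements $\pi(xD_c^n)-\pi(x)$ are bounded, and $\E(\varphi\circ\pi)$ is at most a multiple of the nearest neighbor energy of $\varphi$. Since $\Z^2$ is recurrent, so is the walk.

\subsubsection{Case 3: $d=2$, and some Dehn twist has no non-zero power in $H$.}
Some $D_c$ has an infinite orbit, say that of $x_0$. So $x_0D_c^k=v\cdot x_0$ for some $k\geqslant1$ and some non-zero $v\in\Z^2$. Given a finitely supported $u$, put $\varphi(y)=u(y\cdot x_0)$. On the orbit $\Z^2\cdot x_0$, translation by $nv$ is right multiplication by $D_c^{kn}$, and translation by a basis vector is right multiplication by a fixed element of $G$. Hence
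\[
\E(u)\gtrsim\int\big(|\vartheta|^2+|v\cdot\vartheta|\big)\,|\hat\varphi(\vartheta)|^2\,d\vartheta .
\]
The reciprocal of $|\vartheta|^2+|v\cdot\vartheta|$ is integrable on the two-dimensional torus. By Cauchy--Schwarz, $u(x_0)^2\lesssim\E(u)$, so the walk is transient. \qed

\subsection{Concluding remarks:}
Suppose that $g\geqslant3$. Bridson \cite{Bri} and Putman \cite{Put} showed that powers of Dehn twists vanish in the rational first homology of every finite index subgroup that contains them. So the condition on twists in Corollary~\ref{regular} holds automatically. Ivanov has asked whether some finite index subgroup of $G$ maps onto $\Z$. By the corollary, this happens if and only if the Teichm\"uller flow is ergodic over some infinite regular cover of a finite cover of moduli space. Our argument does not decide whether such a cover exists in these genera.

\end{document}
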